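\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\sq}{^{\otimes2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\allowdisplaybreaks

\title{Renormalization of the fully nonlinear parabolic Anderson model in two dimensions}
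\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We renormalize the equation $\partial_tu=F(D^2u)+b(u)\xi$ on the two dimensional torus, where $\xi$ is a spatial white noise and $F$ is uniformly elliptic, positively homogeneous, and either convex, concave, or $C^{1,\alpha}$ away from the origin. For initial values on which $b$ is positive, two counterterms give convergence in law to a semilinear parabolic Anderson model with an effective diffusion matrix. For every nonlinear Bellman operator, including those of Pucci, the limit is driven in part by a new white noise independent of $\xi$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The generalized parabolic Anderson model (PAM) $\partial_tu=\Delta u+b(u)\xi$, with a spatial white noise $\xi$ on $\T$, was among the first equations solved by paracontrolled calculus \cite{GIP15} and by regularity structures \cite{Hai14}. It has since served to test how far the principal part of a singular stochastic PDE may depart from the Laplacian. Variable coefficients are treated in \cite{BB21,Sin23,BSS25}, and Hoshino and Takano \cite{HT24} renormalized the PAM with the operator $a(x)\Delta$ when $a$ is only H\"older continuous. The coefficient may also oscillate periodically \cite{CFX24,HS25}, be a smooth function of a fixed mollification of the noise \cite{CS25}, or depend on the solution \cite{OW19,BDH19,GH19,BHK22}. In all these works the equation is linear in the second derivatives, with a continuous coefficient that can be frozen at small scales.

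After semilinear and quasilinear equations come the \emph{fully nonlinear} ones. They appear as soon as the coefficient is optimized rather than prescribed. For example, maximizing the Feynman--Kac functional of the linear PAM over all adapted diffusion matrices with values in a set $\mathcal K$ leads to $\partial_tu=\sup_{A\in\mathcal K}A:D^2u+u\xi$. The optimal coefficient is discontinuous in general, and it depends on the noise at its finest scale. Moreover, $D^2u$ is as singular as $\xi$, so the equation is not subcritical and cannot be expanded around a linear one. To our knowledge, no singular stochastic PDE of this class has been renormalized.

Our purpose is to do so for the fully nonlinear PAM. Let $\Sy$ be the space of symmetric $2\times2$ matrices, fix $0<\lambda\le\Lambda$, and set
$$
\cE=\{A\in\Sy\,;\,\lambda\le A\le\Lambda\},\qquad \cP(M)=\max_{A\in\cE}A:M.
$$
Throughout the paper, $F:\Sy\to\R$ has the following properties.
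\begin{itemize}
\item[(F1)] (Uniform ellipticity) $F(M+N)-F(M)\le\cP(N)$ for all $M,N\in\Sy$.
\item[(F2)] (Homogeneity) $F(tM)=tF(M)$ for all $t\ge0$ and $M\in\Sy$.
\item[(F3)] $F$ is convex, or concave, or in $C^{1,\alpha}_{\rm loc}(\Sy\setminus\{0\})$ for some $\alpha\in(0,1]$.
\end{itemize}
This includes $\sup_{A\in\mathcal K}A:M$ for every nonempty $\mathcal K\subset\cE$, with no smoothness and no restriction on $\Lambda/\lambda$. With $\xi_\e$ the noise mollified at scale $\e$, we study
\begin{equation}\label{eq:PAM}
\partial_tu_\e=F(D^2u_\e)+b(u_\e)(\xi_\e-c_\e)-C_\e(bb')(u_\e),\qquad u_\e(0)=u_0,
\end{equation}
where $u_0$ is H\"older continuous and $b(u_0)>0$. We find constants $c_\e=\bar c\,\e^{-1}+O(1)$ and $C_\e=O(|\log\e|)$ such that $u_\e$ converges in law to the renormalized solution of
\begin{equation}\label{eq:limit}
\partial_tu=\bar A:D^2u+b(u)\zeta,\qquad\zeta=\xi+\sqrt{\sigma^2-1}\,\xi',
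\end{equation}
for as long as this solution exists (see Theorem \ref{thm:main}). Here $\bar A\in\cE$ and $\sigma\ge1$ are constants, and $\xi'$ is a white noise independent of $\xi$. The convergence is global in time for $b(u)=u$ and for positive $b\in C_b^3$. If $F$ is convex or concave but not linear, then $\bar c\ne0$ and $\sigma>1$. Thus renormalization makes the principal part linear, and the nonlinearity survives in the effective matrix and in a new noise. In particular, there is no convergence in probability in these cases.

The proof is built on the corrector $\phi$, which solves $F(D^2\phi)+\xi_\e={\rm const}$. It has three main steps.
\begin{itemize}
\item[(i)]
We prove that $F$ is almost affine on a large ball around $D^2\phi(x)$ for most $x$ (Theorem \ref{thm:lin}). For convex $F$ this means that the Hessian avoids the corners of $F$. It follows from a second variation in the noise and a nondegeneracy estimate that is uniform in the coefficients.
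\item[(ii)]
We homogenize the operator linearized at $D^2\phi$, together with its products with $\nabla\phi$. We then show that $\phi$ and the renormalized square of $\nabla\phi$ converge to a Gaussian field and the corresponding Wick square (Theorem \ref{thm:CLT}). No finite Wiener chaos is available, and we use Gaussian isoperimetry instead.
\item[(iii)]
We convert solutions of the effective equation into classical sub- and supersolutions of \eqref{eq:PAM} (Proposition \ref{prop:barrier}). Hence no a priori estimate on $u_\e$ is needed.
\end{itemize}

Several ideas come from earlier work. Our change of unknown is that of Lamperti, Doss, and Sussmann, and for linear $b$ it is the exponential transform of \cite{HL15}. Step (iii) is a singular version of the perturbed test function method \cite{Eva92}. That weak convergence of the invariant density and of its product with the coefficient implies homogenization is used in \cite{AFL22}. Sensitivity estimates with respect to the randomness go back to Naddaf and Spencer and to \cite{GO11}. They are combined with Stein's method in \cite{Nol14} and used to construct models in \cite{LOTT24}. Step (i) relies on a Jacobian bound of Alessandrini and Nesi \cite{AN09}. For stochastic homogenization of fully nonlinear equations with data of order one, see \cite{CSW05,AS14}. New noises also arise from variance blow-up in semilinear equations \cite{Hai25,GH26}, but there the noise is multiplied by a vanishing constant, whereas \eqref{eq:PAM} needs no such factor. We do not treat $x$-dependent $F$, initial values on which $b$ changes sign, or Isaacs operators outside (F3).

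Section \ref{sec:pre} collects elliptic estimates and a concentration inequality. Steps (i) and (ii) occupy Sections \ref{sec:lin} and \ref{sec:conv}. Section \ref{sec:PAM} contains step (iii) and the main theorem.

\bigskip
\noindent{\bf Notations}
\medskip

Integrals and function spaces are over $\T=\R^2/\mathbb Z^2$ unless indicated, and $\|\cdot\|_q$ is the $L^q$ norm. We write $A:M=\tr(AM)$ and $y\sq=y\otimes y$. For noninteger $\beta$, the space $C^\beta$ is the closure of the smooth functions in $B^\beta_{\infty,\infty}$, and $\Delta_j$ denotes a Littlewood--Paley block. Standard facts on Besov spaces are taken from \cite{BCD}. We fix an even nonnegative $\rho\in C_c^\infty(\R^2)$ supported in the unit ball with $\int_{\R^2}\rho=1$, and set $\rho_\e=\e^{-2}\rho(\cdot/\e)$ and $\xi_\e=\rho_\e*\xi$. The parameter $\e$ is always sufficiently small. Constants hidden in $\lesssim$ do not depend on $\e$, and $\theta>0$ is an exponent that may decrease from line to line.

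\section{Preliminaries}\label{sec:pre}

This section prepares the deterministic and the probabilistic tools.

\subsection{Elliptic equations in the plane}

All constants in this subsection depend only on the ellipticity. The first lemma is classical and goes back to Cordes and Campanato.

\begin{lem}\label{lem:lin}
There is $p\in(2,3)$ such that the following holds for every measurable $a:\T\to\cE$. We set $1/p_*=1/2-1/p$.
\begin{itemize}
\item[(i)] There is a unique $m\in L^2$, called the \emph{invariant density} of $a$, with $\int m=1$ and $\int ma:D^2w=0$ for all $w\in H^2$. It satisfies $m\ge0$ and $\|m\|_p\lesssim1$.
\item[(ii)] For $q\in[2,p]$ and $f\in L^q$, the equation $a:D^2w=f-\int mf$ has a unique solution $w\in W^{2,q}$ with mean zero, and $\|w\|_{W^{2,q}}\lesssim\|f\|_q$.
\item[(iii)] If $m'$ is the invariant density of $a'$, then $\|m'-m\|_2+\|m'a'-ma\|_2\lesssim\|a'-a\|_1^{1/p_*}$.
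\item[(iv)] For any $A\in\Sy$, $w\in H^2$, and smooth $\psi$,
\begin{equation}\label{eq:divcurl}
\int\psi\,(ma-A):D^2w=-\int(ma-A):(2\nabla\psi\otimes\nabla w+wD^2\psi).
\end{equation}
In particular, $\|(ma-A):D^2w\|_{H^{-5}}\lesssim\|ma-A\|_{H^{-1}}\|w\|_{H^2}$.
\end{itemize}
\end{lem}

\begin{proof}
With $r=2/\tr a$, we have
$$
ra:D^2w=\Delta w+e_1(w_{11}-w_{22})+2e_2w_{12},\qquad(e_1^2+e_2^2)^{1/2}\le\tfrac{\Lambda-\lambda}{\Lambda+\lambda}.
$$
The map $\Delta w+{\rm const}\mapsto(w_{11}-w_{22},2w_{12})$ has norm one on $L^2$ and is bounded on $L^q$ for $1<q<\infty$. By interpolation, for $p$ close to $2$, the last two terms define an operator $T$ that is a uniform contraction on $L^q$ for all $q\in[p/(p-1),p]$. Given $f$, solve $z+Tz=f$ and write $z=\Delta w+\int z$, so that $ra:D^2w=f-\int z$. The functional $f\mapsto\int z$ is represented by some $n$ with $\|n\|_p\lesssim1$ and $\int n=1$, and it vanishes on functions of the form $ra:D^2w$. If $f\ge0$ is bounded, Bony's maximum principle \cite{Bon67} at a maximum point of $w$ gives $\int z\ge0$. Hence $n\ge0$, and $m=rn/\int rn$ has the properties in (i). Applying the construction to $r(f-\int mf)$ proves (ii), which in turn implies that $m$ is unique.

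For $f$ and $w$ as in (ii),
$$
\int(m'-m)f=\int m'(a-a'):D^2w\lesssim\|a-a'\|_{p_*}\|f\|_2.
$$
Since $a$ and $a'$ are bounded, this gives (iii). Finally, (iv) is the identity $\int(ma-A):D^2(\psi w)=0$.
\end{proof}

\begin{lem}\label{lem:cell}
Let $H:\Sy\to\R$ satisfy {\rm(F1)}. For H\"older continuous $f$, there is a unique pair $(w,\gamma)\in C^2\times\R$ with $\int w=0$ and $H(D^2w)+f=\gamma$. Any two such pairs, associated with continuous functions $f$ and $f'$, satisfy
$$
\|w-w'\|_{W^{2,q}}+|\gamma-\gamma'|\lesssim\|f-f'\|_q\qquad(q\in[2,p]).
$$
\end{lem}

\begin{proof}
A viscosity solution exists by \cite{Eva92}. It is $C^2$ by Nirenberg's estimate in the plane \cite{Nir53} and \cite[Theorem 8.1]{CC95}. By (F1), we have $H(D^2w)-H(D^2w')=a:D^2(w-w')$ for a measurable $a:\T\to\cE$, so Lemma \ref{lem:lin} gives the estimate.
\end{proof}

The following known results are needed only in Section \ref{sec:lin}.

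\begin{prop}\label{prop:known}
\begin{itemize}
\item[(i)] {\rm\cite{FS84,Bau84,Esc00}}
Let $a:\T\to\cE$ be smooth. Its invariant density $m$ is a positive $A_\infty$ weight. In particular, it is doubling and $|\{m\le t\}|\lesssim t^\theta$. There is $\alpha_0\in(0,1]$ such that every solution of $\sum_{i,j}\partial_i\partial_j(a_{ij}\eta)=0$ in a ball $B(x,r)$ satisfies
$$
\osc_{B(x,tr)}\frac\eta m\lesssim t^{\alpha_0}\int_{B(x,r)}|\eta|\bigg/\int_{B(x,r)}m\qquad(0<t\le1/4).
$$
\item[(ii)] {\rm\cite{AN09}}
Let $\mathsf s$ be a periodic, bounded, measurable, uniformly elliptic matrix field on $\R^2$, not necessarily symmetric. Let $U\in H^1_{\rm loc}(\R^2;\R^2)$ be such that $U(x)-x$ is periodic and $\nabla\cdot\mathsf s\nabla U_i=0$ for $i=1,2$. Then $\det DU$ is an $A_\infty$ weight with mean one. In particular, $\det DU\le t$ only on a proportion $\lesssim t^\theta$ of a period cell.
\end{itemize}
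\end{prop}

\subsection{Gaussian concentration}

We realize $\xi$ on $\Omega=H^{-2}$, with Cameron--Martin space $L^2$. For a function $X$ on $\Omega$ and $k\in L^2$, we write $X^k(\xi)=X(\xi+k)$.

\begin{lem}\label{lem:conc}
Let $X$ and $L$ be measurable functions on $\Omega$ such that $|X^k-X|\le L(1+\|k\|_2)^3$ everywhere, for all $k\in L^2$. Then $\|X-\E X\|_{L^N(\Omega)}\lesssim\E L$ for every $N\ge1$.
\end{lem}

\begin{proof}
Let $x_0$ be a median of $X$. The set $\{X\le x_0,\ L\le4\E L\}$ has probability at least $1/4$. By the Gaussian isoperimetric inequality \cite[Section 4.3]{Bog98}, its enlargement by the $L^2$ ball of radius $r$ has probability at least $1-Ce^{-r^2/4}$. On this enlargement, $X\le x_0+4(1+r)^3\E L$. The lower tail is treated in the same way.
\end{proof}

\begin{defi}
A family $X=X_\e$ of nonnegative random variables is \emph{tame} if $\E X^N\lesssim\e^{-\kappa}$ for all $N\ge1$ and $\kappa>0$. It is \emph{small} if it is tame and $\E X\lesssim\e^\theta$ for some $\theta>0$.
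\end{defi}

By H\"older's inequality, sums and positive powers of small families are small, and so is the product of a small family and a tame one. The letter $S$ denotes a small family that may change from line to line.

\begin{cor}\label{cor:conc}
Let $W=W_\e$ be a stationary random field such that $\|W\|_2$ is tame and
$$
\Big|\int\psi\,(W^k-W)\Big|\le S\|\psi\|_{C^1}(1+\|k\|_2)^3
$$
for all smooth $\psi$ and all $k\in L^2$. Then $\|W-\E\int W\|_{H^{-1/4}}$ is small.
\end{cor}

\begin{proof}
Lemma \ref{lem:conc} for each Fourier coefficient gives $\E\|W-\E\int W\|_{H^{-3}}^2\lesssim(\E S)^2$. We interpolate this with the $L^2$ bound.
\end{proof}

\section{Linearization along the corrector}\label{sec:lin}

Here we define the corrector and show that $F$ is almost affine near its Hessian.

\subsection{Correctors}

The \emph{corrector} is the pair $(\phi,\gamma)=(\phi_\e,\gamma_\e)$ defined for every $\xi\in\Omega$ by
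$$
F(D^2\phi)+\xi_\e=\gamma,\qquad\int\phi=0.
$$
The first renormalization constant is $c_\e:=\E\gamma$. By uniqueness, $\phi$ is covariant under translations and under $x\mapsto-x$, and hence its law is invariant under these maps. Lemma \ref{lem:cell} gives
\begin{equation}\label{eq:lip}
\|\phi^k-\phi\|_{H^2}+|\gamma^k-\gamma|\lesssim\|k\|_2,\qquad\|\phi\|_{W^{2,p}}\lesssim\|\xi_\e\|_p.
\end{equation}

\begin{lem}\label{lem:phi}
For all $\kappa\in(0,1)$ and $N\ge1$, we have $\E\|\phi\|_{C^{1-\kappa}}^N+\E|\gamma-c_\e|^N\lesssim1$. Moreover, $\|\nabla\phi\|_\infty$ is tame and $\E|\nabla\phi(0)|^4\lesssim|\log\e|^2$.
\end{lem}

\begin{proof}
By \eqref{eq:lip} and Bernstein's inequality, the centered variable $\Delta_j\phi(x)$ changes by at most $C2^{-j}\|k\|_2$ under the shift by $k$. Lemma \ref{lem:conc} and the Besov embedding give the bound on $\phi$. The same lemma applies to $\gamma$.

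Choose $J\lesssim|\log\e|$ with $2^{-J(1-2/p)}\le\e$. Since $W^{2,p}\subset C^{2-2/p}$, the part of $\nabla\phi$ with frequencies above $2^J$ is bounded by $C\e\|\xi_\e\|_p$, which has bounded moments. The remaining part is bounded by $C2^{\kappa J}\|\phi\|_{C^{1-\kappa}}$, so $\|\nabla\phi\|_\infty$ is tame. Its value at $0$ is centered and, by Cauchy--Schwarz in Fourier space, changes by at most $C\sqrt J\|k\|_2$ under the shift. We apply Lemma \ref{lem:conc} once more.
\end{proof}

\subsection{Nondegeneracy of the linear response}

Let $a:\T\to\cE$ be smooth, and write $\cH f=D^2w$ for the solution $w$ of Lemma \ref{lem:lin}-(ii). If $\xi'$ is a white noise, the smallest eigenvalue of the covariance of the Gaussian matrix $\cH\xi'_\e(x)$ is
$$
\mathfrak d(x)=\min_{N\in\Sy,\,|N|=1}\ \sup_{\|k\|_2\le1}\big|N:\cH(\rho_\e*k)(x)\big|^2.
$$
For constant $a$, it is of order $\e^{-2}$. The point of the next lemma is that it uses no modulus of continuity of $a$.

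\begin{lem}\label{lem:nondeg}
Uniformly over smooth $a:\T\to\cE$, we have $|\{x\,;\,\mathfrak d(x)\le\e^{-7/4}\}|\lesssim\e^\theta$.
\end{lem}

\begin{proof}
Set $R=\e^{-1/16}$ and $r=R\e$. Fix a point, taken as the origin, and let $Q_j$ be the square of side $jr$ centered there. It suffices to prove that $\mathfrak d\gtrsim R^{-1}r^{-2}=\e^{-29/16}$ outside a proportion $\lesssim R^{-\theta}$ of $Q_1$.

\step{(1) Three independent Hessians.}
Let $\hat a$ be the periodic extension of $a|_{Q_4}$. By Lemma \ref{lem:lin} on this smaller torus, there is $\hat A\in\cE$ such that, for each $E\in\Sy$, the equation $\hat a:D^2w=\hat A:E$ has a solution of the form $\frac12x\cdot Ex$ plus a periodic function with mean zero. Choose bounded $E_1,E_2,E_3\in\Sy$ such that the first rows of $E_1$ and $E_2$ are $(1,0)$ and $(0,1)$, and
$$
\hat A:E_1=\hat A:E_2=0,\qquad\hat A:E_3=1.
$$
The corresponding solutions $w_i$ satisfy $|w_i|+r|\nabla w_i|\lesssim r^2$ on $Q_4$ and $\|D^2w_i\|_{L^2(Q_4)}\lesssim r$. Dividing the equation by $\hat a_{22}$ and differentiating in $x_1$, we see that $U=(\partial_1w_1,\partial_1w_2)$ satisfies the assumptions of Proposition \ref{prop:known}-(ii) with
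$$
\mathsf s=\begin{pmatrix}\hat a_{11}/\hat a_{22}&2\hat a_{12}/\hat a_{22}\\0&1\end{pmatrix}.
$$
Define $T(x):\R^3\to\Sy$ by $T(x)y=\sum_iy_iD^2w_i(x)$. In the coordinates $(M_{11},M_{12},a:M)$ on $\Sy$, this map is block triangular with determinant $\det DU$. Outside a proportion $\lesssim R^{-\theta}$ of $Q_1$, we have $\det DU\ge R^{-\alpha_0/8}$ and $|T|\le R^{\alpha_0/8}$. There the smallest singular value of $T$ is $\gtrsim R^{-3\alpha_0/8}$.

\step{(2) Approximation by admissible forcing.}
Let $\chi$ be a cutoff at scale $r$, equal to one on $Q_3$ and supported in $Q_4$. The function $f_i=a:D^2(\chi w_i)$ is bounded, supported in $Q_4$, and constant on $Q_3$. Also, $\cH f_i=D^2w_i$ on $Q_1$. Tile $\T$ by squares $q_j$ with side in $[\e/2,\e]$, and set
$$
\psi_j=\rho_\e*{\bf1}_{q_j},\qquad c_{ij}=\frac{\int m\psi_jf_i}{\int m\psi_j},\qquad k_i=\sum_jc_{ij}{\bf1}_{q_j}.
$$
Then $|c_{ij}|\lesssim1$ and $\|k_i\|_2\lesssim r$. Since $\sum_j\psi_j=1$,
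$$
h_i:=f_i-\rho_\e*k_i=\sum_j\psi_j(f_i-c_{ij}).
$$
Each summand has integral zero against $m$, and each nonzero summand is supported in $Q_5\setminus Q_2$.

Let $\Psi\in L^2(Q_1;\Sy)$ have norm one. By Lemma \ref{lem:lin}, there is $\eta$ with $\|\eta\|_2\lesssim1$ such that $\int\Psi:\cH h=\int\eta h$ for all $h\in L^2$. Taking $h=a:D^2\varphi$ with $\varphi$ supported outside $\overline{Q_1}$, we see that $\eta$ solves the adjoint equation there. We apply Proposition \ref{prop:known}-(i) on balls of radius $r/4$ and use that $m$ is doubling. With the sum running over the nonzero summands, we obtain
$$
\Big|\int\eta h_i\Big|\lesssim\sum_j\Big(\osc_{\supp\psi_j}\frac\eta m\Big)\int m\psi_j\lesssim R^{-\alpha_0}\int_{Q_6}|\eta|\lesssim R^{-\alpha_0}r.
$$
Thus $\|\cH h_i\|_{L^2(Q_1)}\lesssim R^{-\alpha_0}r$. Consequently, $|\cH h_i|\le R^{-\alpha_0/2}$ outside a proportion $\lesssim R^{-\alpha_0}$ of $Q_1$.

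Outside the exceptional sets, the map $y\mapsto\sum_iy_i\cH(\rho_\e*k_i)(x)$ therefore has smallest singular value $\gtrsim R^{-3\alpha_0/8}\ge R^{-1/2}$. Since $\|k_i\|_2\lesssim r$, this gives $\mathfrak d(x)\gtrsim R^{-1}r^{-2}$.
\end{proof}

\subsection{Linearization theorem}

Let $\partial F(M)\subset\cE$ be the generalized gradient of $F$ \cite{Cla83}, and let $\mathsf A(M)$ be its element of least norm. The map $\mathsf A$ is Borel and homogeneous of degree zero, and $\mathsf A(M):M=F(M)$. We set
$$
\omega_s(M)=\operatorname{diam}\bigcup_{|N-M|\le s}\partial F(N).
$$
The function $\omega$ is bounded. By the mean value theorem for Lipschitz functions,
\begin{equation}\label{eq:mvt}
|F(M+N)-F(M)-\mathsf A(M):N|\le\omega_{|N|}(M)\,|N|.
\end{equation}

\begin{thm}\label{thm:lin}
The family $\nu:=\int\omega_{\e^{-1/2}}(D^2\phi)$ is small.
\end{thm}

\begin{proof}
Set $s=\e^{-1/2}$. Suppose first that $F$ is $C^{1,\alpha}$ away from the origin. Then $\omega_s(M)\lesssim(s/|M|)^\alpha$ and $|D^2\phi|\gtrsim|\gamma-\xi_\e|$. Since $\xi_\e(x)$ is Gaussian with standard deviation of order $\e^{-1}$, Lemma \ref{lem:phi} gives
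$$
\Pb\big(|\gamma-\xi_\e(x)|\le\e^{-3/4}\big)\le\Pb\big(|\gamma-c_\e|>\e^{-3/4}\big)+\Pb\big(|\xi_\e(x)-c_\e|\le2\e^{-3/4}\big)\lesssim\e^{1/4}.
$$
This proves the assertion in the first case. The concave case reduces to the convex one on replacing $(F,\xi,\phi)$ by $(-F(-\,\cdot),-\xi,-\phi)$. From now on, $F$ is convex.

\step{(1) Smoothing of $F$.}
Let $F_s(M)=\E F(M+sG)$, where $G$ is a standard Gaussian vector in $\Sy$. This function is smooth and convex, and it satisfies (F1). Set $\pi=(F_s-F)/s$. Since $F_s(M)$ is convex in $s$ and $\partial_sF_s=s\tr D^2F_s$, we have
\begin{equation}\label{eq:pi}
0\le\pi\lesssim1,\qquad\pi\le s\tr D^2F_s.
\end{equation}
Let $\ell$ be a supporting affine function of $F$ at $M$. The nonnegative convex function $F-\ell$ has Gaussian average $s\pi(M)$, so it is $\lesssim s\pi(M)$ on $B(M,4s)$. Hence $\omega_{2s}(M)\lesssim\pi(M)$.

Let $(\phi_s,\gamma_s)$ be the corrector for $F_s$, and put $M_s=D^2\phi_s$. We have $F(M_s)+\xi_\e+s\pi(M_s)=\gamma_s$, so Lemma \ref{lem:cell} gives $\|M_s-D^2\phi\|_2\lesssim s\|\pi(M_s)\|_2$. Therefore
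\begin{equation}\label{eq:nupi}
\nu\lesssim\int\omega_{2s}(M_s)+\big|\{|M_s-D^2\phi|>s\}\big|\lesssim\int\pi(M_s).
\end{equation}

\step{(2) Second variation.}
By Schauder theory, $a_s=DF_s(M_s)$ is smooth. Let $m_s$, $\cH_s$, and $\mathfrak d_s$ be associated with it. By the implicit function theorem in H\"older spaces, $(\phi_s,\gamma_s)$ depends smoothly on the forcing. Differentiating the equation twice in a smooth direction $f$ and integrating against $m_s$, we get
$$
\frac{d^2}{dt^2}\gamma_s(\xi_\e+tf)\Big|_{t=0}=\int m_s\,D^2F_s(M_s)[\cH_sf,\cH_sf]\ge0.
$$
The same holds at any smooth forcing, so $\gamma_s$ is convex. Let $\xi'$ be an independent white noise. Then $\xi_\e\pm t\xi_\e'$ has the law of $\sqrt{1+t^2}\,\xi_\e$, and Lemma \ref{lem:cell} gives
$$
t^{-2}\,\E\big[\gamma_s(\xi_\e+t\xi'_\e)+\gamma_s(\xi_\e-t\xi'_\e)-2\gamma_s(\xi_\e)\big]\lesssim\E\|\xi_\e\|_2\lesssim\e^{-1}.
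$$
We let $t\to0$ by Fatou's lemma and then integrate over $\xi'$. This yields
$$
\E\int m_s\,\mathfrak d_s\tr D^2F_s(M_s)\lesssim\e^{-1}.
$$
By \eqref{eq:pi}, it follows that $\E\int m_s\mathfrak d_s\,\pi(M_s)\lesssim\e^{-3/2}$.

\step{(3) Conclusion.}
By Proposition \ref{prop:known}-(i) and Lemma \ref{lem:nondeg}, we have $m_s\ge\e^{1/8}$ and $\mathfrak d_s\ge\e^{-7/4}$ outside a set of measure $\lesssim\e^\theta$. Hence $\E\int\pi(M_s)\lesssim\e^\theta+\e^{1/8}$, and we conclude by \eqref{eq:nupi}.
\end{proof}

In the rest of the paper, $a:=\mathsf A(D^2\phi)$ and $m$ is its invariant density. Chebyshev's inequality shows that, for any function or matrix field $Y$,
\begin{equation}\label{eq:omega}
\int\omega_{|Y|}(D^2\phi)\lesssim\nu+\e^{1/2}\|Y\|_1.
\end{equation}
We take $Y=D^2(\phi^k-\phi)$ and use \eqref{eq:lip} and Lemma \ref{lem:lin}-(iii). This gives the stability estimate
\begin{equation}\label{eq:stab}
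\|m^k-m\|_2+\|m^ka^k-ma\|_2\le S(1+\|k\|_2)\qquad(k\in L^2).
\end{equation}

\section{Convergence of correctors}\label{sec:conv}

We now derive from \eqref{eq:lip} and \eqref{eq:stab} all the stochastic input for the main theorem. We define
$$
A_\e=\E\int ma\in\cE,\qquad C_\e=\E\int ma:\nabla\phi\sq.
$$
By Lemmas \ref{lem:lin} and \ref{lem:phi}, we have $0\le C_\e\lesssim|\log\e|$.

\subsection{Homogenization errors}

\begin{prop}\label{prop:hom}
Set $B=ma-A_\e$. The $H^{-1/4}$ norms of the following fields are small:
$$
m-1,\qquad B,\qquad B\nabla\phi,\qquad B:\nabla\phi\sq-\E\int B:\nabla\phi\sq.
$$
\end{prop}

\begin{proof}
All four fields are stationary and have tame $L^2$ norms. We check the assumption of Corollary \ref{cor:conc} for them in this order. For the first two, it is \eqref{eq:stab}.

Put $w=\phi^k-\phi$, so that $\|w\|_{H^2}\lesssim\|k\|_2$. The increment of the third field is $(B^k-B)\nabla\phi^k+B\nabla w$. When tested against $\psi$ with $\|\psi\|_{C^1}\le1$, it is
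$$
\lesssim S(1+\|k\|_2)(\|\nabla\phi\|_\infty+\|k\|_2)+\|B\|_{H^{-1}}\|k\|_2,
$$
as required. Moreover, $\E\int B\nabla\phi=0$, because this integral changes sign under $x\mapsto-x$.

The increment of the fourth field is
$$
(B^k-B):(\nabla\phi^k)\sq+2B\nabla\phi\cdot\nabla w+B:\nabla w\sq.
$$
When tested against $\psi$, it is
$$
\lesssim S(1+\|k\|_2)(\|\nabla\phi\|_\infty+\|k\|_2)^2+\|B\nabla\phi\|_{H^{-1}}\|k\|_2+\|B\|_{H^{-1/4}}\|k\|_2^2.
$$
Here we used that $H^1\subset L^4$, and that a product of two $H^1$ functions lies in $W^{1,3/2}\subset H^{1/4}$.
\end{proof}

\subsection{Effective constants}

Let $\mu=\rho_\e*m$, and let $\Pi_n$ be the projection onto the $n$-th Wiener chaos. We define
$$
\sigma_\e^2=\sum_{n\ge0}\frac{\E|\Pi_n\mu(0)|^2}{n+1}.
$$
Since $\E\mu(0)=1$ and $\E\mu(0)^2\lesssim1$, we have $1\le\sigma_\e\lesssim1$.

\begin{prop}\label{prop:const}
There are $\bar A\in\cE$, $\sigma\ge1$, and $\bar c\in\R$ such that
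$$
|A_\e-\bar A|+|\sigma_\e-\sigma|\lesssim\e^\theta,\qquad c_\e=\bar c\,\e^{-1}+O(1).
$$
\end{prop}

\begin{proof}
Let $\e'=\e/K$ with $K\in[1,2]$. By summation over dyadic scales, it suffices to show that, uniformly in $K$,
$$
|\e'c_{\e'}-\e c_\e|\lesssim\e,\qquad|A_{\e'}-A_\e|+|\sigma_{\e'}-\sigma_\e|\lesssim\e^\theta.
$$
Take a white noise $\hat\xi$ on $\T$, jointly Gaussian with $\xi$, such that $K^{-1}\hat\xi(\cdot/K)=\xi$ on $(-\frac12,\frac12)^2$. Let $\hat\phi,\hat\gamma,\hat a,\hat m$ be built from $\hat\xi$ with the parameter $\e'$, and set
$$
\tilde\phi=K\hat\phi(\cdot/K),\qquad\tilde\gamma=\hat\gamma/K,\qquad\tilde a=\hat a(\cdot/K),\qquad\tilde m=\hat m(\cdot/K).
$$
We write $B_r=B(0,r)$. By (F2), we have $F(D^2\tilde\phi)+\xi_\e=\tilde\gamma$ on $B_{0.4}$, and $\tilde a=\mathsf A(D^2\tilde\phi)$.

\step{(1) Comparison of correctors.}
The function $z=\tilde\phi-\phi$ solves $a':D^2z=\tilde\gamma-\gamma$ on $B_{0.4}$, for some $\cE$-valued field $a'$. The maximum principle for $z-(\tilde\gamma-\gamma)|x|^2/(8\Lambda)$ gives $|\tilde\gamma-\gamma|\lesssim\|z\|_\infty$. Taking expectations, we get $|c_{\e'}/K-c_\e|\lesssim1$, which is the first claim.

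If $\chi$ is a cutoff in $B_{0.4}$, then $|a':D^2(\chi z)|\lesssim\|z\|_{C^1}$, which is tame. By Lemma \ref{lem:lin}, the norm $\|D^2z\|_{L^2(B_{0.3})}$ is tame. Hence $\|\tilde a-a\|_{L^1(B_{0.3})}$ is small by \eqref{eq:omega}.

\step{(2) Comparison of invariant densities.}
Now fix a nonnegative $\chi\in C_c^\infty(B_{0.3})$ equal to one on $B_{0.2}$. We apply \eqref{eq:divcurl} and Proposition \ref{prop:hom} on both tori, and use the bound
$$
\Big|\int\chi\tilde m(\tilde a-a):D^2w\Big|\lesssim\|\tilde a-a\|_{L^{p_*}(B_{0.3})}\|w\|_{H^2}.
$$
For all $w\in H^2$, this gives
\begin{equation}\label{eq:twotori}
\int\chi(\tilde m-m)\,a:D^2w=\int\chi(A_{\e'}-A_\e):D^2w+O(S\|w\|_{H^2}).
\end{equation}
Given $E\in\Sy$, fix a smooth periodic $\bar w$ with $D^2\bar w=E$ on $B_{0.3}$. Let $w$ be given by Lemma \ref{lem:lin}-(ii) with $f=A_\e:D^2\bar w$. The left hand side of \eqref{eq:twotori} is then $O(S)$, because $m-1$ and $\tilde m-1$ are small in $H^{-1}$. Moreover,
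$$
A_\e:D^2(w-\bar w)=-B:D^2w+(m-1)f-m\int(m-1)f
$$
is small in $H^{-5}$, and hence so is $D^2(w-\bar w)$. Thus \eqref{eq:twotori} reads $(A_{\e'}-A_\e):E=O(S)$. Taking expectations gives $|A_{\e'}-A_\e|\lesssim\e^\theta$.

Returning to \eqref{eq:twotori} with an arbitrary $f\in L^2$, we find that $\|\chi(\tilde m-m)\|_2$ is small. By stationarity and the triangle inequality,
$$
|\sigma_{\e'}-\sigma_\e|\lesssim\|\rho_\e*(\tilde m-m)\|_{L^2(\Pb\otimes dx|_{B_{0.1}})}\lesssim\e^\theta.\qedhere
$$
\end{proof}

We set $\bar C_\e=\E\int\bar A:\nabla\phi\sq=O(|\log\e|)$ and $Z_\e=\bar A:\nabla\phi\sq-\bar C_\e$. Combining the last two propositions, we see that the fields
\begin{equation}\label{eq:errors}
m-1,\qquad ma-\bar A,\qquad(ma-\bar A)\nabla\phi,\qquad m(a:\nabla\phi\sq-C_\e)-Z_\e
\end{equation}
have small $H^{-1/4}$ norms.

\begin{prop}\label{prop:sigma}
If $\bar c\ne0$, then $\sigma>1$. If $F$ is convex or concave and not linear, then $\bar c\neq0$.
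\end{prop}

\begin{proof}
Since $a:D^2\phi=F(D^2\phi)$, we have $\gamma=\int m\xi_\e$. For $t\in(0,1)$, we replace $\xi_\e$ by $\rho_\e*\xi_{t\e}$, at a cost $\E\|\xi_\e-\rho_\e*\xi_{t\e}\|_2\lesssim t/\e$. As $\xi_{t\e}(0)$ lies in the first chaos,
$$
\e|c_\e|\lesssim\e\,\big|\E[\mu(0)\xi_{t\e}(0)]\big|+t\lesssim t^{-1}\big(\E|\Pi_1\mu(0)|^2\big)^{1/2}+t\lesssim t^{-1}(\sigma_\e^2-1)^{1/2}+t.
$$
Letting $\e\to0$ and then $t\to0$, we see that $\sigma=1$ forces $\bar c=0$.

Let $F$ be convex and not linear. There are distinct $A,A'\in\cE$ with $F(M)\ge\max(A:M,A':M)$ for all $M$. The stationary field $W=\gamma-\xi_\e-A:D^2\phi$ is nonnegative and has mean $c_\e$. So does the field $W'$ defined with $A'$. They satisfy
$$
A':D^2W-A:D^2W'=(A-A'):D^2\xi_\e.
$$
We convolve with $\rho_\e$ and evaluate at $0$. The left hand side has $L^1(\Omega)$ norm $\lesssim\e^{-2}c_\e$. The right hand side is Gaussian with standard deviation $\e^{-3}\|(A-A'):D^2(\rho*\rho)\|_{L^2(\R^2)}$, and this norm is nonzero. Hence $\bar c>0$. The concave case follows by symmetry.
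\end{proof}

\subsection{Convergence of the enhanced corrector}

Let $\zeta$ be as in \eqref{eq:limit}, and let $\Phi$ be the solution with mean zero of $\bar A:D^2\Phi+\zeta=\int\zeta$. Let $Z$ be the Wick square
$$
Z=\lim_{\ell\downarrow0}\Big(\bar A:\nabla(\rho_\ell*\Phi)\sq-\E\big[\bar A:\nabla(\rho_\ell*\Phi)(0)\sq\big]\Big).
$$
As is well known \cite{HL15}, this limit exists in probability in $C^{-\kappa}$ for every $\kappa>0$.

\begin{thm}\label{thm:CLT}
For every $\kappa\in(0,1)$, the quadruple $(\xi,\gamma-c_\e,\phi,Z_\e)$ converges in law to $(\xi,\int\zeta,\Phi,Z)$ in $H^{-2}\times\R\times C^{1-\kappa}\times C^{-\kappa}$.
\end{thm}

\begin{proof}
Set $\zeta_\e=\gamma-c_\e-\bar A:D^2\phi$, and consider $X=\langle\zeta_\e,\psi\rangle+\langle\xi,\psi'\rangle$ for smooth $\psi$ and $\psi'$. This variable is centered, and by \eqref{eq:lip} it is Lipschitz along $L^2$, uniformly in $\e$. It therefore has a bounded Malliavin derivative $DX$, which agrees almost surely with its directional derivative \cite[Section 5.11]{Bog98}.

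\step{(1) Malliavin derivative.}
For $\|k\|_2\le1$ and $t\in(0,1]$, put $w=(\phi^{tk}-\phi)/t$ and $\dot\gamma=(\gamma^{tk}-\gamma)/t$. By \eqref{eq:mvt},
$$
a:D^2w+e=\dot\gamma-\rho_\e*k,\qquad|e|\le\omega_{|D^2w|}(D^2\phi)\,|D^2w|.
$$
By \eqref{eq:omega} and H\"older's inequality with the exponents $(p,p_*,2)$, we have $\|me\|_1\le S$. Moreover,
$$
t^{-1}(\zeta_\e^{tk}-\zeta_\e)=m\,(\rho_\e*k)+(1-m)\dot\gamma+me+(ma-\bar A):D^2w.
$$
When tested against $\psi$, the last three terms are $O(S)$ uniformly in $t$ and $k$. Since $\|\rho_\e*(\psi m)-\psi\mu\|_2\lesssim\e$, the norm $\|DX-\psi\mu-\psi'\|_2$ is small.

\step{(2) Gaussian limit.}
Let $\xi''$ be an independent copy of $\xi$ and put $\xi_{(s)}=s\xi+\sqrt{1-s^2}\,\xi''$. The Gaussian covariance identity \cite[Section 2.9]{NP12} gives
$$
\E[Xe^{iyX}]=iy\,\E[e^{iyX}\Gamma],\qquad\Gamma=\int_0^1\big\langle DX(\xi),DX(\xi_{(s)})\big\rangle\,ds.
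$$
By the first step, the integrand differs by a small quantity from
$$
Y_s=\int\big(\psi\mu(\xi)+\psi'\big)\big(\psi\mu(\xi_{(s)})+\psi'\big).
$$
By \eqref{eq:stab} and Lemma \ref{lem:conc} for the pair $(\xi,\xi'')$, we have $\E|Y_s-\E Y_s|\lesssim\e^\theta$ uniformly in $s$. By Mehler's formula, the mean of $\mu(\xi)(x)\,\mu(\xi_{(s)})(x)$ is $\sum_ns^n\E|\Pi_n\mu(0)|^2$. Hence
$$
\Gamma\to\Sigma:=\sigma^2\int\psi^2+2\int\psi\psi'+\int\psi'^2\qquad\text{in }L^1.
$$
The characteristic function $\varphi$ of $X$ thus satisfies $\varphi'(y)=-y\Sigma\varphi(y)+o(1)$ locally uniformly. So $X$ converges in law to a centered Gaussian variable with variance $\Sigma$, which is the variance of $\langle\zeta,\psi\rangle+\langle\xi,\psi'\rangle$. Together with the tightness from Lemma \ref{lem:phi}, this proves the convergence of the first three components.

\step{(3) Wick square.}
We may take $\kappa$ small. Bony's decomposition and the embedding $B^\beta_{2,\infty}\subset B_{\infty,\infty}^{\beta-1}$ give
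$$
\|f_1f_2\|_{C^{-4\kappa}}\lesssim\|f_1\|_{C^{-2\kappa}}\|f_2\|_{H^{1-2\kappa}}.
$$
Define $Z_{\e,\ell}$ in the same way as $Z_\e$, with $\rho_\ell*\phi$ in place of $\phi$. With $w=\phi^k-\phi$, the increment of $Z_\e$ is $\bar A(2\nabla\phi+\nabla w)\cdot\nabla w$. That of $Z_{\e,\ell}$ is the same expression with both factors mollified. The operator $1-\rho_\ell*$ has norm $\lesssim\ell^\kappa$ from $C^{-\kappa}$ to $C^{-2\kappa}$ and from $H^1$ to $H^{1-2\kappa}$. Therefore
$$
\|(Z_\e-Z_{\e,\ell})^k-(Z_\e-Z_{\e,\ell})\|_{C^{-4\kappa}}\lesssim\ell^\kappa(1+\|\phi\|_{C^{1-\kappa}})(1+\|k\|_2)^2.
$$
We apply Lemma \ref{lem:conc} to the centered variables $\Delta_j(Z_\e-Z_{\e,\ell})(x)$. The Besov embedding then gives $\E\|Z_\e-Z_{\e,\ell}\|_{C^{-5\kappa}}\lesssim\ell^\kappa$, uniformly in $\e$. For fixed $\ell$, the field $Z_{\e,\ell}$ converges jointly with the first three components, by the second step and the moment bounds of Lemma \ref{lem:phi}. Letting $\ell\downarrow0$ completes the proof, as $\kappa$ is arbitrarily small.
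\end{proof}

\section{Parabolic Anderson model}\label{sec:PAM}

We turn to the equation \eqref{eq:PAM}. Fix $b\in C^3(\R)$ such that $b$ and $bb'$ are globally Lipschitz. Fix also $\beta\in(0,1/2)$ and $u_0\in C^\beta$ with $b(u_0)>0$ on $\T$. For each $\e$, the equation has a unique global viscosity solution $u_\e$, and the comparison principle holds \cite{CIL92}.

Let $I$ be the component of $\{b>0\}$ that contains the range of $u_0$. Let $\Theta:\R\to I$ be a diffeomorphism solving $\Theta'=b(\Theta)$, and set $g=b'\circ\Theta\in C^2(\R)$. For $U=\Theta(h)$, we have
$$
D^2U=b(U)\big(D^2h+g(h)\nabla h\sq\big).
$$
Write $\cQ[v]=g(\phi+v)\nabla(\phi+v)\sq$. By (F2), the function $\Theta(\phi+v)$ is a classical supersolution of the equation in \eqref{eq:PAM} if and only if
\begin{equation}\label{eq:super}
\partial_tv\ge F\big(D^2\phi+D^2v+\cQ[v]\big)-F(D^2\phi)+\gamma-c_\e-C_\e\,g(\phi+v).
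\end{equation}
Subsolutions correspond to the reverse inequality.

\subsection{Solution theory for the limit equation}

Set $\kappa=\beta/10$. For deterministic data $(c,\Phi,Z)\in\R\times C^{1-\kappa}\times C^{-\kappa}$, we consider
\begin{equation}\label{eq:v}
\partial_tv=\bar A:D^2v+c+g(\Phi+v)\big\{Z+2\bar A\nabla\Phi\cdot\nabla v+\bar A:\nabla v\sq\big\},\qquad v(0)=v_0.
\end{equation}

\begin{lem}\label{lem:young}
For $v_0\in C^\beta$, the equation \eqref{eq:v} has a unique maximal mild solution on an interval $[0,T_*)$, $T_*>0$, such that
$$
\sup_{0<t\le T}\big(\|v(t)\|_{C^\beta}+t^{(1+2\kappa-\beta)/2}\|v(t)\|_{C^{1+2\kappa}}\big)<\infty\qquad(T<T_*).
$$
If $T_*<\infty$, then $\|v(t)\|_{C^\beta}$ is unbounded as $t\uparrow T_*$. The time $T_*$ is lower semicontinuous in $(c,\Phi,Z,v_0)$, and the solution is continuous in these data for the above norm. For a fixed smooth $v_0$, the solution is bounded in $L^\infty([0,T];C^{3/2})\cap C^{1/5}([0,T];C^1)$, locally uniformly in $(c,\Phi,Z)$.
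\end{lem}

\begin{proof}
Multiplication is continuous from $C^{2\kappa}\times C^{-\kappa}$ to $C^{-\kappa}$. On bounded sets for the above norm, the nonlinearity at time $s$ is therefore bounded in $C^{-\kappa}$, and Lipschitz in $v$ and in the data, with constants $\lesssim s^{-(1+2\kappa-\beta)}$. By the heat semigroup estimates, its Duhamel integral on $[0,T]$ gains the factor $T^{(\beta-5\kappa)/2}$. The contraction principle gives all the assertions but the last one.

For smooth $v_0$, the same argument works for a short time in $C([0,T];C^{1+2\kappa})$ without a weight. Hence the nonlinearity is bounded in $C^{-\kappa}$ on the whole of $[0,T]$. It follows that $v$ is bounded in $C^{3/2}$ and $\partial_tv$ in $C^{-1/2}$, and we conclude by interpolation.
\end{proof}

\begin{defi}\label{def:sol}
The \emph{renormalized solution} of \eqref{eq:limit} is $u=\Theta(\Phi+v)$ on $[0,T_*)$, where $v$ solves \eqref{eq:v} with the data $(\int\zeta,\Phi,Z)$ of Theorem \ref{thm:CLT} and $v_0=\Theta^{-1}(u_0)-\Phi$.
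\end{defi}

\begin{rem}\label{rem:global}
If $\zeta$ is mollified, the same formulas give the classical solution of
$$
\partial_tu=\bar A:D^2u+b(u)(\rho_\ell*\zeta)-\E\big[\bar A:\nabla(\rho_\ell*\Phi)(0)\sq\big](bb')(u).
$$
Thus $u$ is the usual solution of \cite{GIP15,Hai14,HT24}, with a particular choice of the finite part of the renormalization constant. For positive $b\in C_b^3$, we have $T_*=\infty$ almost surely by the global well-posedness results of \cite{CFW24,SZZ26}. The latter is stated on $\R^2$, so it covers any constant $\bar A$ after a linear change of variables. The same holds for $b(u)=u$, by linearity and the strong maximum principle of \cite{CFG17}. The proofs below do not use these facts.
\end{rem}

\subsection{Sub- and supersolutions}

The next statement is deterministic.

\begin{prop}\label{prop:barrier}
Consider a sequence $\e\to0$ and, for each $\e$, a realization of the noise. Assume the following.
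\begin{itemize}
\item[(i)] $(\gamma-c_\e,\phi,Z_\e)\to(c,\Phi,Z)$ in $\R\times C^{1-\kappa}\times C^{-\kappa}$.
\item[(ii)] $\|\nabla\phi\|_\infty\lesssim\e^{-\kappa'}$ for every $\kappa'>0$.
\item[(iii)] $\nu$ and the $H^{-1/4}$ norms of the fields \eqref{eq:errors} are $\lesssim\e^\theta$.
\end{itemize}
Let $v$ solve \eqref{eq:v} on $[0,T_*)$ with $v_0=\Theta^{-1}(u_0)-\Phi$. Then $u_\e\to\Theta(\Phi+v)$ uniformly on $[0,T]\times\T$ for every $T<T_*$.
\end{prop}

\begin{proof}
We construct supersolutions. Let $a_0=\mathsf A(D^2\phi)$. In this proof, $a$ denotes a smooth $\cE$-valued field with $\|a-a_0\|_1\le\e$, and $m$ denotes its invariant density. By Lemma \ref{lem:lin}-(iii), the assumption (iii) remains valid with a smaller $\theta$.

\step{(1) Effective equation.}
Fix $T<T'<T_*$ and a small $\delta>0$. Choose a smooth $v_0^\delta$ within $\delta$ of $v_0$, both in $C^\beta$ and in $L^\infty$. Let $\bar v$ solve \eqref{eq:v} with the data $(\gamma-c_\e+\delta,\phi,Z_\e)$ and the initial value $v_0^\delta+2\delta$. By Lemma \ref{lem:young}, $\bar v$ exists on $[0,T']$ for small $\e$, and
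\begin{equation}\label{eq:vbar}
\lim_{\delta\to0}\lim_{\e\to0}\bar v=v\qquad\text{uniformly on }[0,T']\times\T.
\end{equation}
For fixed $\delta$, it is bounded in $L^\infty_tC^{3/2}\cap C_t^{1/5}C^1$. From here on, constants may depend on $\delta$. Set
\begin{align*}
\bar\cN&=\gamma-c_\e+\delta+\bar A:\cQ[\bar v]-\bar C_\e\,g(\phi+\bar v),\\
\cN&=\gamma-c_\e+\delta+a:\cQ[\bar v]-C_\e\,g(\phi+\bar v).
\end{align*}
Then $\partial_t\bar v=\bar A:D^2\bar v+\bar\cN$. By (ii), the norm of $\cN$ in $C_t^{1/5}L^\infty$ is $\lesssim\e^{-\kappa'}$ for every $\kappa'>0$. Moreover,
\begin{align*}
m\cN-\bar\cN&=(m-1)(\gamma-c_\e+\delta)+g(\phi+\bar v)\big\{m(a:\nabla\phi\sq-C_\e)-Z_\e\big\}\\
&\quad+g(\phi+\bar v)\big\{2(ma-\bar A)\nabla\phi\cdot\nabla\bar v+(ma-\bar A):\nabla\bar v\sq\big\}.
\end{align*}
Functions in $C^{1/2}$ are multipliers on $H^{-1/4}$. Hence (iii) gives $\sup_t\|m\cN-\bar\cN\|_{H^{-1/4}}\lesssim\e^\theta$.

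\step{(2) Linear correction.}
Let $\tau=\e^{\theta_1}$, where $\theta_1>0$ is chosen below. The exponents $\theta$ will not depend on $\theta_1$. A superscript $\tau$ denotes a smooth average in time over $[t,t+\tau]$. For $t\in[0,T]$, set $f=\partial_t\bar v^\tau-\cN^\tau$ and define $w(t)$ by
$$
a:D^2w=f-\int mf,\qquad\int w=\int\bar v^\tau.
$$
By Schauder theory, $w$ is smooth in $t$ with values in $C^2$. For $j\in\{0,1\}$, we have $\|\partial_t^jf\|_\infty\lesssim\tau^{-1-j}$, and therefore
\begin{equation}\label{eq:w2p}
\|\partial_t^jw\|_{W^{2,p}}\lesssim\tau^{-2}.
\end{equation}
The function
$$
mf-\bar A:D^2\bar v^\tau=(m-1)\partial_t\bar v^\tau-(m\cN-\bar\cN)^\tau
$$
and its time derivative are $O(\e^\theta\tau^{-2})$ in $H^{-1/4}$. Integrating in space, we get the same bound for $\int mf$ and its time derivative. Next, we write
$$
\bar A:D^2(w-\bar v^\tau)=-(ma-\bar A):D^2w+(mf-\bar A:D^2\bar v^\tau)-m\int mf.
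$$
By Lemma \ref{lem:lin}-(iv), this implies $\|\partial_t^j(w-\bar v^\tau)\|_{H^{-3}}\lesssim\e^\theta\tau^{-2}$. The same function is $O(\tau^{-2})$ in $C^{2-2/p}$ by \eqref{eq:w2p}. Interpolation gives
$$
\|\partial_t^j(w-\bar v^\tau)\|_{C^1}\lesssim\e^\theta\tau^{-2}.
$$
We take $\theta_1$ so small that $\e^\theta\tau^{-2}\le\tau$. Then $\sup_t\|w-\bar v\|_{C^1}\lesssim\tau^{1/5}$, and uniformly on $[0,T]\times\T$,
\begin{equation}\label{eq:weq}
\partial_tw-a:D^2w-\cN=\partial_t(w-\bar v^\tau)+\int mf+\cN^\tau-\cN=o(1).
\end{equation}

\step{(3) Nonlinear correction.}
Set $Y=D^2w+\cQ[w]$ and $Y_*=\sup_{t\le T}|Y|$. By \eqref{eq:w2p} and (ii), we have $\|Y_*\|_p\lesssim\tau^{-2}$. By \eqref{eq:mvt}, the continuous function
$$
e=\sup_{t\le T}\big|F(D^2\phi+Y)-F(D^2\phi)-a:Y\big|
$$
is bounded by $\big(\omega_{Y_*}(D^2\phi)+|a-a_0|\big)Y_*$. Fix $q\in(2,p)$. By H\"older's inequality and \eqref{eq:omega},
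$$
\|e\|_q\lesssim\tau^{-2}\big(\e^\theta+\e^{1/2}\tau^{-2}\big)^{1/q-1/p}\lesssim\tau,
$$
after decreasing $\theta_1$ if necessary. Choose a smooth $\hat e\ge e$ with $\|\hat e\|_q\lesssim\tau$. By Lemma \ref{lem:cell}, there are $\psi\in C^2$ and $\hat\gamma\in\R$ such that
$$
\cP(D^2\psi)+\hat e=\hat\gamma,\qquad\|\psi\|_{C^1}+|\hat\gamma|\lesssim\tau.
$$
We set $V=w+\psi$. Note that $\psi$ does not depend on time.

\step{(4) Comparison.}
Both $V$ and $w$ are within $O(\tau^{1/5})$ of $\bar v$ in $C^1$. By (ii) and $C_\e\lesssim|\log\e|$, the terms $\cQ[\,\cdot\,]$ and $C_\e g(\phi+\cdot)$ change uniformly by $o(1)$ when one of these three functions is replaced by another. By (F1), the right hand side of \eqref{eq:super} evaluated at $V$ is therefore at most
$$
a:Y+e+\cP(D^2\psi)+\gamma-c_\e-C_\e g(\phi+\bar v)+o(1)\le a:D^2w+\cN-\delta+o(1).
$$
By \eqref{eq:weq}, the last expression equals $\partial_tV-\delta+o(1)$. Also, $\phi+V(0)\ge\Theta^{-1}(u_0)+\delta-o(1)$. For small $\e$, the comparison principle gives $u_\e\le\Theta(\phi+V)$ on $[0,T]\times\T$. By \eqref{eq:vbar},
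$$
\limsup_{\e\to0}\sup_{[0,T]\times\T}\big(u_\e-\Theta(\Phi+v)\big)\le0.
$$
For the opposite inequality, we replace the shifts $\delta$ and $2\delta$ by $-\delta$ and $-2\delta$, take $V=w-\psi$, and use $F(M-D^2\psi)\ge F(M)-\cP(D^2\psi)$.
\end{proof}

\subsection{Renormalization of the fully nonlinear PAM}

We can now state and prove the main result.

\begin{thm}\label{thm:main}
Let $F$ satisfy {\rm(F1)--(F3)}. There are constants
$$
c_\e=\bar c\,\e^{-1}+O(1),\qquad0\le C_\e\lesssim|\log\e|,\qquad\bar A\in\cE,\qquad\sigma\ge1,
$$
depending only on $F$ and $\rho$, with the following properties. Let $b$ and $u_0$ be as at the beginning of this section, and let $u$ and $T_*$ be as in Definition \ref{def:sol}.
\begin{itemize}
\item[(i)]
For every sequence $\e_n\to0$, one can realize white noises $\xi^n$ and the pair $(\xi,\zeta)$ of \eqref{eq:limit} on one probability space, with $\xi^n\to\xi$ almost surely in $H^{-2}$, so that the solutions $u_{\e_n}$ of \eqref{eq:PAM} driven by $\xi^n$ satisfy
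$$
{\bf1}_{\{T<T_*\}}\sup_{[0,T]\times\T}|u_{\e_n}-u|\to0\quad\text{in probability, for every }T>0.
$$
\item[(ii)]
If $T_*=\infty$ almost surely, as in the cases of Remark \ref{rem:global}, then $(\xi,u_\e)$ converges in law to $(\xi,u)$ in $H^{-2}\times C([0,T]\times\T)$ for every $T>0$.
\item[(iii)]
If $F$ is convex or concave and not linear, then $\bar c\ne0$ and $\sigma>1$. If in addition $T_*=\infty$ almost surely, then $u$ is not a function of $\xi$, and $u_\e$ does not converge in probability in $C([0,T]\times\T)$ for any $T>0$.
\end{itemize}
\end{thm}

\begin{proof}
The constants are those of Sections \ref{sec:lin} and \ref{sec:conv}. By Theorem \ref{thm:CLT} and Skorokhod's representation theorem, we may assume that $(\xi^n,\gamma-c_{\e_n},\phi,Z_{\e_n})$ converges almost surely, where the last three components are built from $\xi^n$. The limit determines $\zeta=c-\bar A:D^2\Phi$, and the assumption (i) of Proposition \ref{prop:barrier} holds.

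Any subsequence has a further subsequence along which $\e$ decays geometrically. Along it, the other two assumptions hold almost surely by Markov's inequality and the Borel--Cantelli lemma. Indeed, $\|\nabla\phi\|_\infty$ is tame by Lemma \ref{lem:phi}, while $\nu$ and the norms of the fields \eqref{eq:errors} are small. Proposition \ref{prop:barrier} gives almost sure convergence along this subsequence on $\{T<T_*\}$. This proves (i), and (ii) follows from it.

The first part of (iii) is Proposition \ref{prop:sigma}. Suppose that $u|_{[0,T]\times\T}$ is a function of $\xi$, and condition on $\xi$ and on the nonzero Fourier modes of $\xi'$. This fixes $\Phi$, $Z$, and $v=\Theta^{-1}(u)-\Phi$. The equation \eqref{eq:v} then determines $c=\int\zeta$. However, the conditional law of $\int\zeta$ is Gaussian with variance $\sigma^2-1>0$, which is a contradiction. Finally, a limit of $u_\e$ in probability would be a function of $\xi$, and by (ii) the same would be true of $u$.
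\end{proof}

\end{document}
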